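\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Wc}{\mathcal W}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Multilevel Monte Carlo beyond Order One Half for Lipschitz Diffusions using Recycled Random Signs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the computation of $\EE[\psi(X_T)]$ for a diffusion whose coefficients are only assumed to be globally Lipschitz. In this setting the Multilevel Monte Carlo (MLMC) Euler method, with or without importance sampling, reaches accuracy $\varepsilon$ at cost $O(\varepsilon^{-2}\log^2\varepsilon)$, because the variance of a level decreases exactly as fast as its cost increases. We construct a hierarchy of explicitly coupled schemes for which the variance decreases strictly faster. No differentiability, commutativity or non degeneracy is required. The schemes converge in Wasserstein distance with an order larger than $1/2$ in terms of their cost. For every Lipschitz payoff, they yield an unbiased estimator whose variance and expected cost are bounded by a polynomial in the dimension, hence a complexity $\mathrm{poly}(\text{dimension})\,\varepsilon^{-2}$. In any fixed dimension, the cost can be lowered further to $O(\varepsilon^{-2+\kappa})$ with $\kappa>0$. The construction expands a stochastic integral along the binary digits of the Brownian path, and lets the fine level reuse, as its own digits, random signs drawn by the coarse level.
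\end{abstract}

\section{Introduction}

Option prices and many other quantities take the form $\EE[\psi(X_T)]$, where $X$ solves the stochastic differential equation (SDE)
\begin{equation}\label{eq:sde}
dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad X_0=x_0\in\RR^d,
\end{equation}
driven by a Brownian motion $W$ in $\RR^q$. The basic assumption of the subject is that $b$, $\sigma$ and $\psi$ are globally Lipschitz. Under this assumption, the Euler scheme with $n$ steps has a strong error of order $n^{-1/2}$.

The MLMC method of Giles \cite{Gil}, preceded by the works of Heinrich \cite{Hei} and Kebaier \cite{Keb}, starts from approximations $X^\ell$ of increasing accuracy and from the identity
\[
\EE[\psi(X_T)]=\EE[\psi(X_T^{\ell_0})]+\sum_{\ell>\ell_0}\EE[\psi(X_T^\ell)-\psi(X_T^{\ell-1})].
\]
Suppose that two consecutive levels can be sampled together in such a way that
\begin{equation}\label{eq:rates}
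\text{cost}=O(2^{\gamma\ell}),\qquad \EE|X_T^\ell-X_T^{\ell-1}|^2=O(2^{-\beta\ell}).
\end{equation}
If $\beta>\gamma$, a root mean squared error (RMSE) $\varepsilon$ costs $O(\varepsilon^{-2})$, as if $X_T$ could be sampled exactly. Moreover, choosing the level at random then gives an unbiased estimator with finite variance and finite expected cost, see McLeish \cite{McL} and Rhee and Glynn \cite{RG}. The Euler scheme lies on the boundary $\beta=\gamma=1$. There, the cost is $O(\varepsilon^{-2}\log^2\varepsilon)$ and the randomization argument fails.

Kebaier and Lelong \cite{KL} equip each level of the Euler estimator with its own optimized Girsanov change of measure. They prove a central limit theorem with the best variance available in this family. This improves the constant in front of $2^{-\ell}$ in the variance of level $\ell$, but $\beta$ and $\gamma$ are unchanged, and the squared number of levels remains in their cost. It is natural to ask whether any method can achieve $\beta>\gamma$ on the whole Lipschitz class.

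There is a classical obstacle. Clark and Cameron \cite{CC} showed that no scheme based on $n$ Brownian increments has strong order larger than $1/2$, even for linear coefficients. The known ways around it rely on further assumptions. The Milstein scheme and the antithetic estimator of Giles and Szpruch \cite{GS} need differentiable coefficients, together with L\'evy areas for the former and some smoothness of $\psi$ for the latter. Parametrix estimators \cite{AK} need ellipticity. The couplings of Davie \cite{Dav} and of Flint and Lyons \cite{FL} need smooth coefficients, and they are existence results rather than sampling procedures. Alfonsi, Jourdain and Kohatsu-Higa \cite{AJK} point out the value that a constructive coupling of order larger than $1/2$ would have for multidimensional MLMC. For Lipschitz data, we know of no published bound better than that of \cite{Gil}.

In this work, we answer the question positively, for every SDE with Lipschitz coefficients.
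\begin{itemize}
\item We construct schemes and explicit couplings satisfying \eqref{eq:rates} with $\beta-\gamma=1/(1200\,dq)$ and with constants polynomial in $d$ and $q$. In particular, $n$ operations suffice to sample $X_T$ up to a Wasserstein error $O(n^{-1/2-1/(2500\,dq)})$ (Theorem~\ref{thm:main}).
\item For every Lipschitz $\psi$, we obtain an unbiased estimator whose variance and expected cost are polynomial in $d$ and $q$. An RMSE $\varepsilon$ therefore costs $\mathrm{poly}(d,q)\,\varepsilon^{-2}$ (Theorem~\ref{thm:unbiased}). The exponent $2$ is the smallest one that can hold in all dimensions.
\item In each fixed dimension, an RMSE $\varepsilon$ can be reached without bias at cost $O(\varepsilon^{-2+\kappa})$ for some $\kappa>0$ (Theorem~\ref{thm:below}).
\end{itemize}
All operations are counted, not only the evaluations of the coefficients. These are complexity results: the gain appears at very fine levels, and we do not claim a practical speed up.

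The idea is as follows. Over a short block of time, the SDE reduces to an integral $\int f(W_t)\,dW_t$ with $f$ Lipschitz. We split this integral into its conditional mean given $W$ on a grid, and a remainder. The conditional mean is a finite dimensional integral, which stratified sampling computes faster than Monte Carlo. The remainder is a martingale $\sum_\nu s_\nu v_\nu$, where the signs $s_\nu$ are the binary digits that describe the path between the grid points. It is as large as the error of the Euler scheme and too expensive to compute. However, it has many small terms, so that its law depends mostly on how many vectors $v_\nu$ lie near each given value. We estimate these counts from a few terms picked at random, which we call probes. This gives the following method.

\medskip
\noindent\fbox{\parbox{0.97\linewidth}{
\textbf{Algorithm 1.} Sketch of two coupled levels on one block.
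\begin{enumerate}[nosep]
\item Sample $W$ on the coarse grid.
\item Coarse level: estimate the conditional means. In each step, draw one probe and multiply its vector by a sum of many random signs.
\item Fine level: refine the path digit by digit. Use as the digit $s_\nu$ a sign that the coarse level attached to a vector close to $v_\nu$. Supply the probes of the fine level with signs in the same way.
\end{enumerate}}}
\medskip

\noindent Each level has exactly its own law, while the two remainders almost cancel.

Section~\ref{sec:scheme} defines the scheme. In Section~\ref{sec:ml}, we couple the levels and study the unbiased estimator. Section~\ref{sec:below} goes below the Monte Carlo cost in fixed dimension. In Section~\ref{sec:disc}, we discuss the scope of the results and the origin of the tools. Two elementary lemmas are proved in the appendix.

\section{Discretization with conditional means and probes}\label{sec:scheme}

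\subsection{Notation and general assumptions}

After a translation and a change of time, we may take $x_0=0$ and $T=1$. We make a single assumption on the equation.
\begin{enumerate}[label=$(\mathcal H)$]
\item There is a known $\Lambda\ge1$ such that $|b(0)|+|\sigma(0)|\le\Lambda$ and
\[
|b(x)-b(y)|+|\sigma(x)-\sigma(y)|\le\Lambda|x-y|,\qquad x,y\in\RR^d .
\]
\end{enumerate}
We use the following conventions.
\begin{itemize}
\item $|\cdot|$ is the Euclidean or Frobenius norm, $\|\cdot\|_p$ is the $L^p(\PP)$ norm with $p\ge2$, and $\Wc_2$ is the quadratic Wasserstein distance between the laws of two random vectors.
\item $C$ denotes constants depending only on $\Lambda$, and $C_p$ constants depending only on $\Lambda$ and $p$. The letter $A$ denotes constants of the form $C(d+q)^c$, where $c$ is an absolute constant. All of them may change from line to line.
\item $\Phi$ is the standard normal distribution function. Its inverse is applied to vectors coordinatewise. A random sign is uniform on $\{-1,1\}$.
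\item Costs are measured in the real number model. One unit is charged for an arithmetic operation, a comparison, an integer part, an array access, a uniform random number, or an evaluation of an elementary function, of $\Phi$, $\Phi^{-1}$, $b$, $\sigma$ or $\psi$.
\end{itemize}

\subsection{General framework}

Let $f:\RR^q\to\RR^{d\times q}$ be Lipschitz. For a dyadic interval $D=[s,s+\eta]\subset[0,1]$, with length $|D|=\eta$ and halves $D^-,D^+$, we set
\[
W_D=(W_s,W_{s+\eta}),\qquad I_D(f)=\int_Df(W_t)\,dW_t,\qquad M_D(f)=\EE[I_D(f)\mid W_D].
\]
Let $\Gc_\eta$ be generated by the values of $W$ at the multiples of $\eta$. By the Markov property, $M_D(f)=\EE[I_D(f)\mid\Gc_\eta]$. In L\'evy's construction of Brownian motion,
\begin{equation}\label{eq:mid}
W_{s+\eta/2}=\tfrac12(W_s+W_{s+\eta})+\tfrac12\sqrt\eta\,\Phi^{-1}(U_D),
\end{equation}
where the $U_D$ are independent and uniform on $(0,1)^q$, and those with $|D|\le\eta$ are independent of $\Gc_\eta$.

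We halve the cube $(0,1)^q$ repeatedly, along the coordinates taken in cyclic order. Let $\Qc_i$ be the family of the $2^i$ boxes obtained after $i$ cuts. Each $Q\in\Qc_{i-1}$ splits into $Q^-,Q^+\in\Qc_i$. Let $Q_{D,i}\in\Qc_i$ be the box containing $U_D$, and put $s_{D,i}=\pm1$ when $Q_{D,i}=Q_{D,i-1}^\pm$. The \emph{digits} $s_{D,i}$ are independent random signs. We define
\[
\mu_D(f;Q)=\EE[I_D(f)\mid W_D,\ U_D\in Q],\qquad v_D(f;Q)=\tfrac12\big(\mu_D(f;Q^+)-\mu_D(f;Q^-)\big).
\]
A \emph{label} is a pair $\nu=(D,i)$ with $i\ge1$. Its \emph{datum} is $(\nu,W_D,Q_{D,i-1})$, and its vector is $v_\nu(f)=v_D(f;Q_{D,i-1})$.

We have $\mu_D(f;Q_{D,i})-\mu_D(f;Q_{D,i-1})=s_{D,i}v_{D,i}(f)$. Applying the martingale convergence theorem, first to the digits of $U_D$ and then to the successive dyadic grids, we get in $L^2$
\begin{align}
M_{D^-}(f)+M_{D^+}(f)&=M_D(f)+\sum_{i\ge1}s_{D,i}\,v_{D,i}(f),\label{eq:doob1}\\
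I_D(f)&=M_D(f)+\sum_{D'\subset D}\sum_{i\ge1}s_{D',i}\,v_{D',i}(f).\label{eq:doob2}
\end{align}
Each digit is independent of the coarser grids and of the previous digits, so the terms of these series are orthogonal.

Fix a dyadic number $H=2^{-h}$. For dyadic $\tau\le H$, let $\Dc_\tau$ be the set of dyadic intervals of length $\tau$ in $[0,H]$. Let $\Lc_\tau$ be the set of labels $(D,i)$ with $D\subset[0,H]$ and $|D|\le\tau$. From \eqref{eq:doob2} and It\^o's isometry,
\begin{equation}\label{eq:parseval}
\sum_{D\in\Dc_\tau}\EE|M_D(f)|^2+\sum_{\nu\in\Lc_\tau}\EE|v_\nu(f)|^2=\int_0^H\EE|f(W_t)|^2\,dt .
\end{equation}
We shall often use that the sum of $|D|^2$ over the dyadic intervals $D\subset[0,H]$ with $|D|\le\tau$ equals $2H\tau$.

\subsection{Estimation of the conditional means}

For $w,w',z\in\RR^q$, $\phi\in[0,\pi/2]$ and $y=(w'-w)/\sqrt\eta$, let
\begin{multline*}
\Gamma_\eta(w,w';\phi,z)=f(w)(w'-w)\\
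+\pi\sqrt\eta\,\sin\phi\,\Big[f\big(w+\sqrt\eta\,\sin\phi\,(y\sin\phi+z\cos\phi)\big)-f(w)\Big](y\cos\phi-z\sin\phi).
\end{multline*}

\begin{lemma}\label{lem:bridge}
Let $|D|=\eta$. On $\{W_D=(w,w')\}$, we have $M_D(f)=\EE[\Gamma_\eta(w,w';\phi,z)]$, where $\phi$ is uniform on $[0,\pi/2]$ and $z$ is an independent standard normal vector.
\end{lemma}

\begin{proof}
Write $D=[s,s+\eta]$. Given $W_D$ and the path up to time $t\in D$, the increment of $W$ over $[t,t']\subset D$ has mean $(t'-t)(w'-W_t)/(s+\eta-t)$. Taking conditional expectations in the Riemann sums of $I_D(f)$ and passing to the limit gives
\[
M_D(f)=\int_0^1\EE\Big[f(W_{s+u\eta})\,\frac{w'-W_{s+u\eta}}{1-u}\,\Big|\,W_D\Big]\,du .
\]
The passage to the limit is justified because the integrand is continuous on $[0,1)$ and is $O((1-u)^{-1/2})$. Conditionally on $W_D$, the vector $W_{s+u\eta}$ has the law of $w+\sqrt\eta\,(uy+\sqrt{u(1-u)}\,z)$. The substitution $u=\sin^2\phi$ yields
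\[
M_D(f)=2\sqrt\eta\int_0^{\pi/2}\sin\phi\;\EE\Big[f\big(w+\sqrt\eta\,\sin\phi\,(y\sin\phi+z\cos\phi)\big)(y\cos\phi-z\sin\phi)\Big]\,d\phi .
\]
For the constant function $f(w)$, this expression equals $f(w)(w'-w)$. The result follows by subtraction.
\end{proof}

For $W_D=(w,w')$ and $\theta=(\zeta,\phi,z)$, we put
\[
F_D(\theta)=\Gamma_{\eta/2}(w,\bar w;\phi,z)+\Gamma_{\eta/2}(\bar w,w';\phi,z),\qquad \bar w=\tfrac12(w+w')+\tfrac12\sqrt\eta\,\zeta .
\]
We identify a point $(u,t,u')\in(0,1)^q\times(0,1)\times(0,1)^q$ with $\theta=(\Phi^{-1}(u),\pi t/2,\Phi^{-1}(u'))$. By Lemma~\ref{lem:bridge} and \eqref{eq:mid}, $\mu_D(f;Q)$ is the average of $F_D$ over $Q\times(0,1)^{q+1}$.

Given an integer $a\ge0$, called the \emph{precision}, we halve this last box $a$ times along its $2q+1$ coordinates in cyclic order. We draw one uniform point in each of the $2^a$ cells, independently, and denote by $\hat\mu^a_D(f;Q)$ the average of $F_D$ over these points. This estimator is unbiased, linear in $f$, and costs $A2^a$. We set
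\[
\hat M^a_D(f)=\hat\mu_D^a(f;(0,1)^q),\qquad
\hat v^a_D(f;Q)=\tfrac12\big(\hat\mu_D^a(f;Q^+)-\hat\mu^a_D(f;Q^-)\big),\qquad
\hat v^a_{D,i}(f)=\hat v_D^a(f;Q_{D,i-1}).
\]
Each use of these estimators is made with fresh points. Finally, let
\[
\delta_a=2^{-a(1+1/(6q))},\qquad\text{so that}\quad 4^{-a}\le\delta_a .
\]

\begin{lemma}\label{lem:strat}
Let $f$ be $\lambda$-Lipschitz, $D=[s,s+\eta]$ and $\nu=(D,i)$. Then, omitting the argument $f$,
\begin{enumerate}[label=(\roman*)]
\item $\|\hat M_D^a-f(W_s)(W_{s+\eta}-W_s)\|_p+\|\hat v_\nu^a\|_p\le C_p\,q\lambda\eta$;
\item $\EE|\hat M^a_D-M_D|^2+\EE|\hat v^a_\nu-v_\nu|^2\le A\lambda^2\eta^2\delta_a$;
\item $\EE|I_D-M_D|^2\le q\lambda^2\eta^2$, and $\sum_{i>qj}\EE|v_{D,i}|^2\le A\lambda^2\eta^22^{-j/2}$ for every integer $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_D=(w,w')$ and $y=(w'-w)/\sqrt\eta$, which is standard normal. The difference $F_D(\theta)-f(w)(w'-w)$ is the sum of $(f(\bar w)-f(w))(w'-\bar w)$ and of the second terms of the two functions $\Gamma_{\eta/2}$. Each of these three terms has the form
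\[
\sqrt\eta\,\big[f(w+\sqrt\eta\,l_1)-f(w+\sqrt\eta\,l_2)\big]\,l_3 ,
\]
where $l_1,l_2,l_3$ are linear combinations of $y,\zeta,z$ whose coefficients are fixed trigonometric polynomials in $\phi$. With $R=1+|y|+|\zeta|+|z|$, and $R'$ defined likewise from $\theta'$, we deduce
\begin{equation}\label{eq:Flip}
|F_D(\theta)-f(w)(w'-w)|\le C\lambda\eta R^2,\qquad
|F_D(\theta)-F_D(\theta')|\le C\lambda\eta(R+R')^2|\theta-\theta'| .
\end{equation}

Let $Q$ be uniform in $\Qc_i$, $i\ge0$, and independent of $W_D$. The box $Q_{D,i-1}^\pm$, with a random choice of sign, has this law. By convexity, it is therefore enough for (i) and (ii) to bound $\hat\mu_D^a(f;Q)-f(w)(w'-w)$ and $\hat\mu_D^a(f;Q)-\mu_D(f;Q)$.

Choose one of the $2^a$ cells uniformly, and let $\theta,\theta'$ be two independent uniform points of this cell. Each of them is uniform on the unit cube, so that $\|R^2\|_p\le C_pq$. Jensen's inequality and \eqref{eq:Flip} give (i).

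The cell is uniformly chosen in a regular grid having at least $n=2^{\lfloor a/(2q+1)\rfloor}$ intervals along each axis. By Lemma~\ref{lem:quantile}, $\EE|\theta-\theta'|^4\le A/n$. From \eqref{eq:Flip} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:osc}
\EE|F_D(\theta)-F_D(\theta')|^2\le A\lambda^2\eta^2n^{-1/2}.
\end{equation}
Since the points in different cells are independent,
\[
\EE|\hat\mu^a_D(f;Q)-\mu_D(f;Q)|^2=2^{-a-1}\,\EE|F_D(\theta)-F_D(\theta')|^2 .
\]
As $n^{-1/2}\le\sqrt2\,2^{-a/(6q)}$, this proves (ii).

The first bound in (iii) follows from $\EE|I_D-M_D|^2\le\EE|I_D-f(W_s)(W_{s+\eta}-W_s)|^2$ and It\^o's isometry. By \eqref{eq:doob1}, the sum in (iii) equals $\EE|M_{D^-}+M_{D^+}-\mu_D(f;Q_{D,qj})|^2$. By Jensen's inequality, this is at most $\EE|F_D(\zeta,\phi,z)-F_D(\zeta',\phi,z)|^2$, where $\zeta,\zeta'$ come from two independent uniform points of $Q_{D,qj}$. The argument leading to \eqref{eq:osc} applies with $n=2^j$.
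\end{proof}

\subsection{The scheme and its consistency}

Level $\ell$ uses the following parameters:
\[
\tau_\ell=2^{-\ell},\qquad H_\ell=2^{-\lfloor2\ell/3\rfloor},\qquad a_\ell=\Big\lfloor\frac{\ell}{100\,d}\Big\rfloor,\qquad P_\ell=q(4a_\ell+1).
\]
They are the length of a \emph{step}, the length of a \emph{block}, the precision and the number of digits. The squared error of the level will be of order
\[
\rho_\ell=(a_\ell+1)\,\tau_\ell\,\delta_{a_\ell}.
\]
We drop the index $\ell$ when possible. For a step $D\in\Dc_\tau$, let
\[
\Bc_\ell(D)=\{(D',i):\ D'\subset D,\ |D'|\ge4^{-a}\tau,\ 1\le i\le P\}.
\]
This set has $B=B_\ell=(2\cdot4^a-1)P$ elements. One checks directly that
\begin{equation}\label{eq:param}
B\le4q\,16^a,\qquad 16^a\le2^{\ell/3}\le H/\tau,\qquad H^2\le4\tau2^{-\ell/3}\le4\rho,\qquad\rho_{\ell-1}\le8\rho_\ell .
\end{equation}

A \emph{probe} of $D$ is an artificial datum, drawn as follows. Choose a label $(D',i)$ uniformly in $\Bc_\ell(D)$. Draw a pair from the conditional law of $W_{D'}$ given $W_D$, using an auxiliary Brownian bridge. Choose a box $Q$ uniformly in $\Qc_{i-1}$. We write $v_D^\circ(f)$ and $\hat v_D^\circ(f)$ for $v_{D'}(f;Q)$ and $\hat v^a_{D'}(f;Q)$, evaluated with this pair in place of $W_{D'}$. By construction, for any nonnegative function $h$,
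\begin{equation}\label{eq:probe}
B\,\EE[h(\text{probe of }D)\mid\Gc_\tau]=\sum_{\nu\in\Bc_\ell(D)}\EE[h(\text{datum of }\nu)\mid\Gc_\tau].
\end{equation}
Let $S_D$ be a sum of $B$ independent random signs. Our substitute for $\int_0^Hf(W_t)\,dW_t$ is
\begin{equation}\label{eq:J}
J_\ell(f;H)=\sum_{D\in\Dc_\tau}\big(\hat M_D^a(f)+S_D\,\hat v_D^\circ(f)\big),
\end{equation}
where the auxiliary variables of different steps are independent. It is linear in $f$. Its terms are martingale differences, since $M_D(f)$ is centered given the past of $W$ and $S_D$ is symmetric. In particular, $J_\ell(f;H)$ is centered.

A sum of $n\le B$ signs can be drawn in $A(a+1)^2\le A2^a$ operations. Indeed, we split $n$ into powers of two and invert tabulated binomial distribution functions by bisection. The tables take $O(B)$ operations to build, and $B\le4qH_\ell/\tau$. Hence $J_\ell(f;H_\ell)$ costs at most $AH_\ell2^{\ell+a}$.

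\begin{lemma}\label{lem:J}
If $f$ is $\lambda$-Lipschitz and $H=H_\ell$, then
\begin{align}
\|J_\ell(f;H)-f(0)W_H\|_p&\le C_p\,q^{3/2}\lambda H,\label{eq:J1}\\
\EE\Big|J_\ell(f;H)-\sum_{D\in\Dc_\tau}\big(M_D(f)+S_Dv_D^\circ(f)\big)\Big|^2&\le A\lambda^2H\rho,\label{eq:J2}\\
\EE\Big|\sum_{D\in\Dc_\tau}\big(M_D(f)+S_Dv_D^\circ(f)\big)\Big|^2&\le\int_0^H\EE|f(W_t)|^2\,dt .\label{eq:J3}
\end{align}
The last two bounds hold for every dyadic $H\ge\tau$.
\end{lemma}

\begin{proof}
The variable in \eqref{eq:J1} is a sum of $H/\tau$ martingale differences. For $D=[s,s+\tau]$ and $\Delta=W_{s+\tau}-W_s$, the corresponding term is
\[
(f(W_s)-f(0))\Delta+\big(\hat M^a_D(f)-f(W_s)\Delta\big)+S_D\hat v_D^\circ(f).
\]
By Lemma~\ref{lem:strat}(i) and \eqref{eq:param}, its $L^p$ norm is at most $C_pq\lambda(\sqrt{H\tau}+\tau+\tau\sqrt B)\le C_pq^{3/2}\lambda\sqrt{H\tau}$. Burkholder's inequality, whose constant does not depend on the dimension, gives \eqref{eq:J1}.

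In \eqref{eq:J2} and \eqref{eq:J3}, all the terms are orthogonal and $\EE[S_D^2]=B$. By \eqref{eq:probe} and Lemma~\ref{lem:strat}(ii), the left hand side of \eqref{eq:J2} is at most $A\lambda^2\delta_a(H\tau+2PH\tau)$. The bound \eqref{eq:J3} follows from \eqref{eq:probe} and \eqref{eq:parseval}.
\end{proof}

We can now define the scheme. For $x\in\RR^d$, the function $f_x(w)=\sigma(x+\sigma(x)w)$ is $\Lambda^2(1+|x|)$-Lipschitz. With $H=H_\ell$, let
\begin{equation}\label{eq:Psi}
\Psi_\ell(x)=x+H\,b\big(x+\sqrt{HU}\,\sigma(x)G\big)+J_\ell(f_x;H),
\end{equation}
where $U$ is uniform on $(0,1)$ and $G$ is standard normal in $\RR^q$, both independent of the rest. The scheme is the Markov chain $X_0^\ell=0$, $X^\ell_{t+H}=\Psi_\ell(X_t^\ell)$, with independent random inputs in each block. We let $\ell_0$ be the smallest level with $H_{\ell_0}\le q^{-3}$. Note that $2^{\ell_0}\le A$.

\begin{proposition}\label{prop:cons}
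Assume $(\mathcal H)$ and let $\ell\ge\ell_0$. Then
\begin{equation}\label{eq:local}
\|\Psi_\ell(x)-x\|_p\le C_p(1+|x|)\sqrt H,\qquad\|\Psi_\ell(x)-x-\sigma(x)W_H\|_2\le A(1+|x|)H,
\end{equation}
and $\|X^\ell_t\|_p\le C_p$ at all block endpoints. Moreover, $\Wc_2(X_1^\ell,X_1)\to0$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
The drift term in \eqref{eq:Psi} differs from $Hb(x)$ by at most $C_p(1+|x|)H^{3/2}$ in $L^p$. We have $f_x(0)=\sigma(x)$, $\|\sigma(x)W_H\|_p\le C_p|\sigma(x)|\sqrt H$ and $q^{3/2}H\le\sqrt H$. Thus \eqref{eq:local} follows from \eqref{eq:J1}. Since the terms $J_\ell$ are martingale differences, Burkholder's inequality gives
\[
\|X^\ell_{jH}\|_p^2\le C_pH\sum_{i<j}(1+\|X^\ell_{iH}\|_p^2),
\]
and Gronwall's lemma yields the moment bound.

Finally, $\Psi_\ell(x)$ is the Euler update $x+Hb(x)+\sigma(x)W_H$, plus a term of $L^2$ norm at most $C(1+|x|)H^{3/2}$, plus a centered term of $L^2$ norm at most $A(1+|x|)H$. By Lemma~\ref{lem:gronwall}, $X_1^\ell$ is within $A\sqrt H$ in $L^2$ of the Euler scheme with step $H$ driven by the same increments. The latter converges to $X_1$ in $L^2$.
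\end{proof}

\section{Multilevel Monte Carlo with recycled signs}\label{sec:ml}

\subsection{Coupling two levels on one block}

Fix $\ell>\ell_0$ and $H=H_\ell$. The parameters $\tau,a,P,B,\rho$ are those of level $\ell$, and $\tau',a',P',B'$ are those of level $\ell-1$. The block $[0,H]$ contains
\[
K=H/\tau'\ge2^{\ell/3-1}
\]
coarse steps, and $K$ is a positive integer. Let $f$ and $f'$ be two $\lambda$-Lipschitz functions, with $\lambda>0$, to be integrated by the fine and the coarse level respectively.

We first sort vectors into finitely many classes. For $v\in\RR^d$, define $\rd(v)$ by rounding each coordinate towards zero to the set $\{j8^{-a}\lambda\tau:\ j\in\mathbb Z,\ |j|<16^a\}$. The range $\Tc$ of this map satisfies
\begin{equation}\label{eq:round}
\#\Tc\le32^{ad},\qquad|\rd(v)|\le\sqrt d\,2^a\lambda\tau,\qquad|\rd(v)-v|\le\sqrt d\,8^{-a}\lambda\tau+\frac{|v|^2}{2^a\lambda\tau}.
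\end{equation}
The \emph{tag} of a datum or probe $((D,i),(w,w'),Q)$ is $\rd(\hat v^a_D(f;Q))$, evaluated at $W_D=(w,w')$ with fresh points. Tags are always computed with the fine function $f$ and the fine precision $a$.

To each $\chi\in\Tc$ we attach a \emph{stack}, that is, an infinite sequence of random signs. The stacks are independent of each other and of everything else. We write $S_n^\chi$ for the sum of the first $n$ signs of the stack $\chi$.

\medskip
\noindent\fbox{\parbox{0.97\linewidth}{
\textbf{Algorithm 2.} Coupling of $J_{\ell-1}(f';H)$ and $J_\ell(f;H)$.
\begin{enumerate}[itemsep=2pt,topsep=3pt]
\item Sample $W$ at the multiples of $\tau'$ in $[0,H]$.
\item \emph{Coarse pass.} For each $D\in\Dc_{\tau'}$, draw a probe of level $\ell-1$ and compute its tag. Let $S_D$ be the sum of the next $B'$ signs of the stack with this tag. Compute $J'$ by \eqref{eq:J}, at level $\ell-1$ and with $f'$.
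\item Return to the beginning of every stack.
\item \emph{Fine pass.} For each $D\in\Dc_{\tau'}$ in turn:
\begin{enumerate}[nosep]
\item For $i=1,\dots,P'$, compute the tag of $((D,i),W_D,Q_{D,i-1})$, and take as $s_{D,i}$ the next sign of the stack with this tag. This determines $Q_{D,i}$.
\item Draw $U_D$ uniformly in $Q_{D,P'}$, and define the midpoint value by \eqref{eq:mid}.
\item For $E=D^-,D^+$, draw a probe of $E$ of level $\ell$. If its label is in $\Bc_{\ell-1}(D)$, compute its tag, and let $S_E$ be the sum of the next $B$ signs of the stack with this tag. Otherwise, let $S_E$ be a sum of $B$ fresh signs.
\end{enumerate}
Compute $J$ by \eqref{eq:J}, at level $\ell$ and with $f$.
\end{enumerate}}}
\medskip

\begin{proposition}\label{prop:block}
Algorithm 2 can be run in $A(a+1)H2^{\ell+a}$ operations. The pair $(W_H,J)$ has the law of $(W_H,J_\ell(f;H))$, the pair $(W_H,J')$ has the law of $(W_H,J_{\ell-1}(f';H))$, and
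\[
\EE|J-J'|^2\le2\int_0^H\EE|f(W_t)-f'(W_t)|^2\,dt+A\lambda^2H\rho .
\]
\end{proposition}

\begin{proof}
Let $N_\chi$ and $N'_\chi$ be the numbers of signs read from the stack $\chi$ in the fine and in the coarse pass.

\medskip\noindent\textbf{Marginal laws.}
In either pass, the stack to be read is chosen from what has been generated earlier in that pass, and the signs taken from it have not yet been read in that pass. By induction, they are independent random signs, independent of all that precedes them in the pass. Each pass, including its tags, therefore has the same law as if it used fresh signs throughout. With fresh signs, the tags have no effect on the output and $U_D$ is uniform. We recover the definitions of $J_{\ell-1}(f';H)$ and $J_\ell(f;H)$.

\medskip\noindent\textbf{Cost.}
The stacks are never written down. The numbers $N'_\chi$ depend only on the coarse tags, which we compute first. We then run the fine pass, sampling each walk $S^\chi$ in increasing order of time, at the positions requested by this pass and at the multiples of $B'$ up to $N'_\chi$. The remaining multiples are sampled at the end. This takes at most $K(P'+3)$ increments, each a sum of at most $B$ signs. Each coarse step requires $O(P')$ estimators of cost $A2^a$. The table of stacks has $\#\Tc\le2K$ entries. The total is at most $AK(a+1)2^a$.

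\medskip\noindent\textbf{Reduction to the stacks.}
We write $Y\approx Y'$ when $\EE|Y-Y'|^2\le A\lambda^2H\rho$. Let $\Bc'$ be the union of the sets $\Bc_{\ell-1}(D)$, $D\in\Dc_{\tau'}$, and let $\chi_\nu$ be the tag of the datum of $\nu$. We claim that
\begin{equation}\label{eq:two}
\sum_{\nu\in\Lc_{\tau'}\setminus\Bc'}\EE|v_\nu(f)|^2\le A\lambda^2H\rho,\qquad
\sum_{\nu\in\Bc'}\EE|\chi_\nu-v_\nu(f)|^2\le A\lambda^2H\rho .
\end{equation}
A label $(D,i)$ in the first sum has $|D|\le4^{-a'}\tau'/2$ or $i>q(4a'+1)$. By \eqref{eq:doob2} and Lemma~\ref{lem:strat}(iii), each of these two families contributes at most $A\lambda^2H\tau4^{-a'}$, and $4^{-a'}\le4\delta_a$. For the second sum, \eqref{eq:round} and Lemma~\ref{lem:strat}(i) and (ii) give, for $\nu=(D,i)$,
\[
\EE|\chi_\nu-v_\nu(f)|^2\le A\lambda^2\Big(|D|^2\delta_a+64^{-a}\tau^2+\frac{|D|^4}{4^a\tau^2}\Big)\le A\lambda^2\big(|D|^2\delta_a+64^{-a}\tau^2\big).
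\]
There are $KB'\le4qK16^a$ labels in $\Bc'$, with at most $P'$ for each interval. Summing proves \eqref{eq:two}.

Since $a'\le a$, we have for each coarse step $D$
\begin{equation}\label{eq:incl}
\Bc_{\ell-1}(D)\subset\{(D,i):i\le P'\}\cup\Bc_\ell(D^-)\cup\Bc_\ell(D^+),
\end{equation}
and the union is disjoint. Within one pass, every sign is independent of the past, and in particular of the exact vector and of the tag attached to it. The errors in the replacements below are thus sums of orthogonal terms, whose second moments are computed by \eqref{eq:probe}. Using \eqref{eq:J2}, then \eqref{eq:doob1} and the first bound in \eqref{eq:two}, and then the second bound, we obtain
\begin{align*}
J&\approx\sum_{E\in\Dc_\tau}\big(M_E(f)+S_Ev_E^\circ(f)\big)\\
&\approx\sum_{D\in\Dc_{\tau'}}\Big(M_D(f)+\sum_{i\le P'}s_{D,i}v_{D,i}(f)\Big)+\sum_{E\in\Dc_\tau}S_Ev_E^\circ(f)\,\mathbf 1_{\{\text{the label of the probe is in }\Bc'\}}\\
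&\approx\sum_{D\in\Dc_{\tau'}}M_D(f)+\sum_{\chi\in\Tc}\chi\,S^\chi_{N_\chi}.
\end{align*}
For the coarse pass, set $g=f-f'$ and $Y=\sum_{D\in\Dc_{\tau'}}(M_D(g)+S_Dv_D^\circ(g))$. By \eqref{eq:J2} at level $\ell-1$, linearity and \eqref{eq:two},
\[
J'\approx\sum_{D\in\Dc_{\tau'}}\big(M_D(f)+S_Dv_D^\circ(f)\big)-Y\approx\sum_{D\in\Dc_{\tau'}}M_D(f)+\sum_{\chi\in\Tc}\chi\,S^\chi_{N'_\chi}-Y .
\]
By \eqref{eq:J3}, $\EE|Y|^2\le\int_0^H\EE|g(W_t)|^2\,dt$. It only remains to prove that
\[
V=\sum_{\chi\in\Tc}\chi\,\big(S^\chi_{N_\chi}-S^\chi_{N'_\chi}\big)\approx0 .
\]

\medskip\noindent\textbf{The two passes read almost the same number of signs.}
Fix $\chi$. Consider the filtration whose $n$-th $\sigma$-algebra is generated by the first $n$ signs of the stack $\chi$ and by all the random inputs other than this stack. The number $N'_\chi$ is known at time $0$. The event $\{N_\chi\le n\}$ is decided by running the fine pass until it ends or asks for sign number $n+1$. Both numbers are therefore bounded stopping times, and optional stopping gives
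\[
\EE\big(S^\chi_{N_\chi}-S^\chi_{N'_\chi}\big)^2=\EE|N_\chi-N'_\chi| .
\]
By \eqref{eq:round} and two applications of the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:V}
\EE|V|^2\le d\,4^a\lambda^2\tau^2\,(\#\Tc)^{3/2}\Big(\sum_{\chi\in\Tc}\EE(N_\chi-N'_\chi)^2\Big)^{1/2}.
\end{equation}

Let $N_{\chi,D}$ and $N'_{\chi,D}$ be the contributions of the coarse step $D$ to $N_\chi$ and $N'_\chi$. Given $\Gc_{\tau'}$, the coarse tags are independent of the fine pass, and the fine pass has the law it would have with fresh signs. Hence the differences $N_{\chi,D}-N'_{\chi,D}$, $D\in\Dc_{\tau'}$, are conditionally independent. By \eqref{eq:probe} at both levels and by \eqref{eq:incl},
\[
\EE[N_{\chi,D}\mid\Gc_{\tau'}]=\sum_{\nu\in\Bc_{\ell-1}(D)}\PP(\chi_\nu=\chi\mid\Gc_{\tau'})=\EE[N'_{\chi,D}\mid\Gc_{\tau'}],
\]
so these differences are also conditionally centered. Moreover, $\sum_\chi N_{\chi,D}\le P'+2B\le3B$ and $\sum_\chi N'_{\chi,D}=B'\le B$. Consequently,
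\[
\sum_{\chi\in\Tc}\EE(N_\chi-N'_\chi)^2=\sum_{D\in\Dc_{\tau'}}\sum_{\chi\in\Tc}\EE(N_{\chi,D}-N'_{\chi,D})^2\le10KB^2 .
\]
Inserting this in \eqref{eq:V} gives
\[
\EE|V|^2\le A\lambda^2\tau^2\,2^{6a+15ad/2}\sqrt K=A\lambda^2\,K\tau^24^{-a}\cdot\frac{2^{8a+15ad/2}}{\sqrt K}.
\]
Since $\ell\ge100\,ad$, we have $\sqrt{2K}\ge2^{50ad/3}\ge2^{8a+15ad/2}$. Finally, $K\tau^24^{-a}\le H\rho$, and the proof is complete.
\end{proof}

\subsection{Convergence rate of the coupled schemes}

We set
\[
\gamma=1+\frac{24q+1}{2400\,dq},\qquad\beta=1+\frac{24q+3}{2400\,dq}=\gamma+\frac1{1200\,dq}.
\]
From $a+1\le Cq\,2^{a/(24q)}$ and $\ell/(100d)-1\le a_\ell\le\ell/(100d)$, we get
\begin{equation}\label{eq:bg}
(a_\ell+1)2^{\ell+a_\ell}\le A2^{\gamma\ell},\qquad\rho_\ell\le A2^{-\beta\ell}.
\end{equation}

\begin{theorem}\label{thm:main}
Assume $(\mathcal H)$. For every $\ell>\ell_0$, the vectors $X_1^\ell$ and $X_1^{\ell-1}$ can be sampled jointly, each with its exact law, in at most $A2^{\gamma\ell}$ operations and in such a way that
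\[
\EE|X_1^\ell-X_1^{\ell-1}|^2\le A2^{-\beta\ell}.
\]
Moreover, $\Wc_2(X_1^\ell,X_1)\le A2^{-\beta\ell/2}$ for all $\ell\ge\ell_0$. In particular, for $n\ge A$, one can sample in $n$ operations a law within $\Wc_2$ distance $An^{-1/2-1/(2500\,dq)}$ of the law of $X_1$.
\end{theorem}

\begin{proof}
Let $H=H_\ell$ and $H'=H_{\ell-1}=kH$, where $k\in\{1,2\}$. We describe the coupling on a coarse block $[t,t+H']$. Let $\Fc$ be the past at time $t$, and put $x=X_t^\ell$, $x'=X_t^{\ell-1}$ and $e=x-x'$.

For $0\le j<k$, let $x_j=X^\ell_{t+jH}$, let $w_j$ be the Brownian increment over $[t,t+jH]$, and define
\[
y_j(w)=x_j+\sigma(x_j)w,\qquad y'_j(w)=x'+\sigma(x')(w_j+w).
\]
On the $j$-th fine block, we run Algorithm 2 with fresh random inputs and with
\[
f=\sigma\circ y_j,\qquad f'=\sigma\circ y'_j,\qquad\lambda=\Lambda^2(1+|x_j|+|x'|).
\]
Denote its outputs by $J_j$ and $J'_j$. The fine chain is updated by \eqref{eq:Psi}, with $J_j$ as its last term. The coarse chain is updated once, with $\sum_jJ'_j$ as its last term. The drift terms use independent variables $U,G$.

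The expression \eqref{eq:J} is additive over the steps. Hence, by Proposition~\ref{prop:block}, $\sum_jJ'_j$ has the law of $J_{\ell-1}(f_{x'};H')$ given $\Fc$. Both chains thus have their exact transition laws. The bound on the cost follows from Proposition~\ref{prop:block} and \eqref{eq:bg}.

Let $\tilde W$ be an independent Brownian motion and let $s\le H$. Then
\begin{align*}
y_j(\tilde W_s)-y'_j(\tilde W_s)={}&e+(\sigma(x)-\sigma(x'))(w_j+\tilde W_s)\\
&+(x_j-x-\sigma(x)w_j)+(\sigma(x_j)-\sigma(x))\tilde W_s .
\end{align*}
The second line vanishes for $j=0$, and is controlled by Proposition~\ref{prop:cons} for $j=1$. Therefore
\begin{equation}\label{eq:pred}
\|y_j(\tilde W_s)-y'_j(\tilde W_s)\|_2\le C\|e\|_2+AH .
\end{equation}
The variables $J_j-J'_j$ are centered given $\Fc$. By Proposition~\ref{prop:block}, \eqref{eq:pred}, the moment bounds and $H^2\le4\rho_\ell$,
\[
\|J_j-J'_j\|_2\le\sqrt H\,\big(C\|e\|_2+A\sqrt{\rho_\ell}\big).
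\]

Let $Z$ be the sum of the $k$ fine drift terms minus the coarse drift term. The drift term in \eqref{eq:Psi} has mean $\int_0^H\EE[b(x+\sigma(x)W_s)]\,ds$. Hence
\[
\EE[Z\mid\Fc]=\sum_{j<k}\int_0^H\EE\big[b(y_j(\tilde W_s))-b(y'_j(\tilde W_s))\mid\Fc\big]\,ds,
\]
which has $L^2$ norm at most $H(C\|e\|_2+A\sqrt{\rho_\ell})$ by \eqref{eq:pred}. Furthermore, by Proposition~\ref{prop:cons},
\[
\|Z-\EE[Z\mid\Fc]\|_2\le\|Z-H'(b(x)-b(x'))\|_2\le CH^{3/2}\le C\sqrt{H\rho_\ell}.
\]
The difference of the two chains at time $t+H'$ is $e+Z+\sum_j(J_j-J'_j)$. In all these bounds, the constant multiplying $\|e\|_2$ does not depend on the dimension. Lemma~\ref{lem:gronwall}, applied on the coarse grid, gives $\EE|X_1^\ell-X_1^{\ell-1}|^2\le A\rho_\ell\le A2^{-\beta\ell}$.

By the triangle inequality and Proposition~\ref{prop:cons}, $\Wc_2(X_1^\ell,X_1)\le\sum_{j>\ell}A2^{-\beta j/2}\le A2^{-\beta\ell/2}$. The last assertion follows since $\beta/(2\gamma)\ge1/2+1/(2500\,dq)$.
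\end{proof}

\subsection{Unbiased estimation, strong law of large numbers and central limit theorem}

We now use the single term estimator of \cite{RG}. Let $Y_{\ell_0}=\psi(X_1^{\ell_0})-\psi(0)$. For $\ell>\ell_0$, let $Y_\ell=\psi(X_1^\ell)-\psi(X_1^{\ell-1})$, computed with the coupling of Theorem~\ref{thm:main}. Draw an independent level $L$ with
\[
\PP(L=\ell)=p_\ell=(1-r)\,r^{\ell-\ell_0},\qquad\ell\ge\ell_0,\qquad r=2^{-(\beta+\gamma)/2},
\]
and set $Z=\psi(0)+Y_L/p_L$. Let $\overline Z_N$ be the average of $N$ independent copies of $Z$.

\begin{theorem}\label{thm:unbiased}
Assume $(\mathcal H)$ and let $\psi$ be $1$-Lipschitz. Then
\[
\EE[Z]=\EE[\psi(X_1)],\qquad\Var(Z)\le A,\qquad\EE[\mathrm{cost}(Z)]\le A .
\]
Consequently, $\overline Z_N\to\EE[\psi(X_1)]$ a.s., and $\sqrt N(\overline Z_N-\EE[\psi(X_1)])$ converges in law to $\mathcal N(0,\Var(Z))$. For $\varepsilon\le1$, an RMSE $\varepsilon$ is reached at expected cost at most $C(d+q)^c\,\varepsilon^{-2}$, where $c$ is an absolute constant and $C$ depends only on $\Lambda$.
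\end{theorem}

\begin{proof}
We have $\EE[Y_\ell^2]\le A2^{-\beta\ell}$ for all $\ell\ge\ell_0$. For $\ell=\ell_0$, this follows from Proposition~\ref{prop:cons} and $2^{\ell_0}\le A$. Thus $\sum_\ell\EE|Y_\ell|<\infty$, and $\EE[Z]=\lim_\ell\EE[\psi(X_1^\ell)]=\EE[\psi(X_1)]$. Since $r\le1/2$,
\begin{equation}\label{eq:single}
\Var(Z)\le\sum_{\ell\ge\ell_0}\frac{\EE[Y_\ell^2]}{p_\ell}\le A\Sigma\,2^{-\beta\ell_0},\qquad
\EE[\mathrm{cost}(Z)]\le\sum_{\ell\ge\ell_0}p_\ell A2^{\gamma\ell}\le A\Sigma\,2^{\gamma\ell_0},
\end{equation}
where $\Sigma=\sum_{j\ge0}2^{-j(\beta-\gamma)/2}\le Cdq$. The limit theorems are the classical ones for independent copies.
\end{proof}

\begin{remark}\label{rem:growth}
Suppose only that $|\psi(x)-\psi(y)|\le c_\psi(1+|x|+|y|)^m|x-y|^\alpha$ for some $m\ge0$ and $\alpha\in(\gamma/\beta,1]$. This includes the class $\mathcal H_1$ of \cite{KL}. Choose $\alpha'\in(\gamma/\beta,\alpha)$. The same inequality holds with $(m+1,\alpha')$ in place of $(m,\alpha)$. H\"older's inequality and the moment bounds then give $\EE[Y_\ell^2]=O(2^{-\alpha'\beta\ell})$ and $\EE[\psi(X_1^\ell)]\to\EE[\psi(X_1)]$. With $\alpha'\beta$ in place of $\beta$ in the definition of $r$, the estimator $Z$ is still unbiased, with finite variance and finite expected cost.
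\end{remark}

\begin{remark}\label{rem:lower}
Take $q=d$, $b=0$ and $\sigma=I_d/\sqrt d$. The problem is then to integrate a $1$-Lipschitz function against a Gaussian measure. By Bakhvalov's lower bound \cite{Bak,Nov}, any randomized algorithm needs, in the worst case, at least $c_d\,\varepsilon^{-2d/(d+2)}$ evaluations of $\psi$, with $c_d>0$. Hence no exponent smaller than $2$ is valid in all dimensions.
\end{remark}

\section{Below the Monte Carlo cost in fixed dimension}\label{sec:below}

In this section, the constants $C$ and $C_p$ may also depend on $d$ and $q$, while $c$ still denotes absolute constants. The variance--cost product of level $\ell$ is at most $C2^{-(\beta-\gamma)\ell}$. To beat $\varepsilon^{-2}$, it is therefore enough to start at a high level and to find a control variate for it. We obtain one by rounding the scheme to a finite Markov chain.

\begin{proposition}\label{prop:finite}
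Assume $(\mathcal H)$. There is an absolute constant $c_1\ge1$ such that, for every $\ell\ge\ell_0$, there is a random vector $\bar X_1^\ell$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The pair $(X_1^\ell,\bar X_1^\ell)$ can be sampled in $C2^{\gamma\ell}$ operations, and $\EE|X_1^\ell-\bar X_1^\ell|^2\le C2^{-\beta\ell}$.
\item For any $\psi$, the value $\EE[\psi(\bar X_1^\ell)]$ can be computed exactly in $C2^{c_1(d+q)\ell}$ operations.
\end{enumerate}
\end{proposition}

\begin{proof}
The increment $\Psi_\ell(x)-x$ is a sum of at most $C2^{c\ell}$ \emph{terms}. These are the drift term and, for each step $D$, the $2^a$ terms $2^{-a}F_D(\theta)$ of $\hat M^a_D$ and the $2^{a+1}$ terms $\pm2^{-a-1}S_DF_{D'}(\theta)$ of $S_D\hat v_D^\circ$.

Given the labels, the boxes and the sums $S_D$, these terms are functions of at most $C2^{c\ell}$ independent \emph{real inputs}. The real inputs are $\sqrt U$ and the coordinates of $G$, of the normalized increments of $W$, of the two standard normal vectors generating the pair of each probe, and of the points $\theta=(\zeta,\phi,z)$. Each of them is either bounded, or standard normal conditioned on an interval of probability at least $2^{-5a-1}$. Their largest modulus $\Xi$ thus satisfies $\|\Xi\|_p\le C_p2^{c\ell}$.

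Each $F_D$ is a sum of a fixed number of expressions $f_x(w_1)w_2$, where $w_1,w_2$ are linear in the normal inputs, with coefficients that are trigonometric polynomials in $\phi$. Therefore, on the set where the inputs have modulus at most $\Xi$, each term is bounded by $C2^{c\ell}(1+|x|)(1+\Xi)^2$ and is Lipschitz in the inputs, for the maximum norm, with the same constant.

Let $\varrho=2^{-k\ell}$, for an integer $k$ to be chosen. We round every real input towards zero to $\varrho\mathbb Z\cap[-1/\varrho,1/\varrho]$, which moves it by at most $\varrho(1+\Xi^2)$. We then round each resulting term to $\varrho\mathbb Z^d$. Call $\bar\Psi(x)$ the map so obtained. The above bounds give
\[
\|\bar\Psi(x)-\Psi_\ell(x)\|_2\le C2^{c\ell}\varrho\,(1+|x|),
\]
with $c$ independent of $k$. We fix the absolute constant $k$ so that the right hand side is at most $C4^{-\ell}$ on the cube $[-4^\ell,4^\ell]^d$. Let $\Pi$ be the projection on this cube. We define $\bar X^\ell_0=0$ and $\bar X^\ell_{t+H}=\Pi\bar\Psi(\bar X_t^\ell)$, with the same random inputs as $X^\ell$.

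Let $e_t=\bar X_t^\ell-X_t^\ell$. The map $\Pi$ is a contraction and $|\Pi x-x|\le4^{-\ell}|x|^2$. By the moment bounds,
\[
\|e_{t+H}\|_2\le\|\Psi_\ell(\bar X_t^\ell)-\Psi_\ell(X_t^\ell)\|_2+C4^{-\ell},\qquad\text{and}\quad4^{-\ell}\le H\sqrt{\rho_\ell}.
\]
The difference on the right hand side is the sum of $e_t$, of a drift part with $L^2$ norm at most $CH\|e_t\|_2$, and of the conditionally centered variable $J_\ell(f_{\bar X^\ell_t}-f_{X^\ell_t};H)$. By \eqref{eq:J2} and \eqref{eq:J3}, with $\lambda\le C(1+|X_t^\ell|+|e_t|)$, this last variable has second moment at most $CH(\|e_t\|_2^2+\rho_\ell)$. Lemma~\ref{lem:gronwall} and \eqref{eq:bg} prove (i).

For (ii), we add the terms one at a time. Between two terms, it is enough to remember
\begin{itemize}[nosep]
\item the counters of the block, the step and the term;
\item the state at the beginning of the block and the current partial sum, both in $\varrho\mathbb Z^d$;
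\item the two sums of rounded normalized increments that give the endpoints of the current step;
\item the current probe, described by its label, its box and its $2q$ rounded inputs, and the sum $S_D$.
\end{itemize}
These are $O(d+q)$ quantities, each taking at most $C2^{c\ell}$ values, and they form a Markov chain. A transition involves $O(q)$ new discrete inputs, each with at most $C2^{c\ell}$ values. Their laws are explicit, in terms of $\Phi$ or of binomial coefficients. There are at most $C2^{c\ell}$ transitions. The Chapman--Kolmogorov equations thus yield the law of $\bar X_1^\ell$ in $C2^{c(d+q)\ell}$ operations.
\end{proof}

\begin{theorem}\label{thm:below}
Assume $(\mathcal H)$ and let $\kappa=1/(1200\,c_1dq(d+q))$. For every $\varepsilon\in(0,1)$, there is an algorithm which, for all $1$-Lipschitz $\psi$, returns an unbiased estimator of $\EE[\psi(X_1)]$ with RMSE at most $\varepsilon$, at expected cost at most $C\varepsilon^{-2+\kappa}$.
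\end{theorem}

\begin{proof}
By Theorem~\ref{thm:unbiased}, we may assume that $\varepsilon$ is small. Let $\ell_1\ge\ell_0$ be the largest level with $2^{c_1(d+q)\ell_1}\le1/\varepsilon$. We compute $\EE[\psi(\bar X_1^{\ell_1})]$ exactly, at cost $C/\varepsilon$.

In the definition of $Z$, we replace $\ell_0$ by $\ell_1$, the constant $\psi(0)$ by $\EE[\psi(\bar X_1^{\ell_1})]$, and the first correction by $Y_{\ell_1}=\psi(X_1^{\ell_1})-\psi(\bar X_1^{\ell_1})$. The resulting estimator is unbiased. As in \eqref{eq:single}, its variance is at most $C2^{-\beta\ell_1}$ and its expected cost is at most $C2^{\gamma\ell_1}$. Averaging $\lceil C\varepsilon^{-2}2^{-\beta\ell_1}\rceil$ copies gives an RMSE at most $\varepsilon$. The total expected cost is at most
\[
C\big(\varepsilon^{-1}+2^{\gamma\ell_1}+\varepsilon^{-2}2^{-(\beta-\gamma)\ell_1}\big)\le C\varepsilon^{-2+\kappa}.\qedhere
\]
\end{proof}

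\section{Discussion}\label{sec:disc}

\subsection{Practical implementation}

The schemes and their coupling use only point values of $b$ and $\sigma$, and do not depend on $\psi$. Coefficients that are also Lipschitz functions of time, and payoffs that depend on integrals $\int_0^Tg(X_t)\,dt$ with $g$ Lipschitz, are covered by adding coordinates to $X$. Discontinuous payoffs and general functionals of the path are not covered.

Our parameters were chosen to keep the proofs short. With them, $a_\ell=0$ for $\ell<100d$, so the gain only starts at levels that are out of numerical reach. For this reason we report no experiments. At usual accuracies, methods that reduce constants, such as that of \cite{KL}, remain the appropriate tool.

\subsection{Comparison with existing algorithms}

The multilevel Richardson--Romberg method of Lemaire and Pag\`es \cite{LP} removes one logarithm from the Euler cost when the weak error has an expansion. The regression estimators of Belomestny, H\"afner, Nagapetyan and Urusov \cite{BHNU} go below $\varepsilon^{-2}$ for smooth data. The quadrature formulas of M\"uller-Gronbach, Ritter and Yaroslavtseva \cite{MRY} are deterministic, with exponents that grow with the dimension. For Lipschitz functionals of the whole path, Creutzig, Dereich, M\"uller-Gronbach and Ritter \cite{CDMR} proved a lower bound of order $\varepsilon^{-2}$ in a cost model that charges for the dimension of each evaluation of the functional. It does not apply to terminal values, as Theorem~\ref{thm:below} confirms. Likewise, Theorem~\ref{thm:main} is consistent with \cite{CC}, since $X_1^\ell$ approximates $X_1$ in law and not along a prescribed Brownian path.

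Several of our ingredients have predecessors. Replacing unresolved scales by a cheaper variable with a similar law is the idea of Wiktorsson \cite{Wik} and Davie \cite{Dav} for L\'evy areas, and of Asmussen and Rosi\'nski \cite{AR} and Dereich \cite{Der} for small jumps. In those works, the law of the unresolved part is known in advance. Here it depends on a rough function and is learnt from the probes. Fomichov, Gonz\'alez C\'azares and Ivanovs \cite{FGI} obtain an implementable coupling of a L\'evy process and a Brownian motion by reordering increments, which is close in spirit to our reuse of signs. Stacks of instructions go back to Diaconis and Fulton \cite{DF}. The gain from stratification is due to Bakhvalov \cite{Bak} and Haber \cite{Hab}. The evaluation of the drift at a random time is used for instance by Kruse and Wu \cite{KW}, and quantized control variates by Pag\`es and Printems \cite{PP}. To our knowledge, the probe scheme \eqref{eq:J} and its exact coupling through the digits of the Brownian path are new.

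\section{Conclusion}

The Lipschitz condition alone is enough to place MLMC in the regime where the variance decreases faster than the cost increases. Every SDE with Lipschitz coefficients therefore admits, for every Lipschitz payoff, an unbiased estimator whose variance and expected cost are polynomial in the dimension. In fixed dimension, the Monte Carlo exponent $2$ can be improved. The exact exponent lies between $2d/(d+2)$ and $2-\kappa$ when $q=d$, and we have not determined it. It is also open whether $\beta-\gamma$ can be made independent of the dimension, which would be a first step towards a practical algorithm.

\appendix
\section{Auxiliary lemmas}

\begin{lemma}\label{lem:quantile}
Divide $(0,1)$ into $n$ equal intervals, choose one of them uniformly, and let $U,U'$ be independent and uniform on it. Then $\EE|\Phi^{-1}(U)-\Phi^{-1}(U')|^4\le C/n$ for an absolute constant $C$.
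\end{lemma}

\begin{proof}
The tail bound $\Phi(-|x|)\le\sqrt{\pi/2}\,\Phi'(x)$ gives $(\Phi^{-1})'(u)\le C/u+C/(1-u)$. Hence
\[
|\Phi^{-1}(U)-\Phi^{-1}(U')|\le C\Big|\log\frac U{U'}\Big|+C\Big|\log\frac{1-U}{1-U'}\Big| ,
\]
and by symmetry it is enough to treat the first term. On the first interval, its fourth moment is a finite constant that does not depend on $n$. On the $j$-th interval, $j\ge2$, we have $|\log(U/U')|\le1/(j-1)$. Averaging over $j$ concludes the proof.
\end{proof}

The next lemma is the usual argument for passing from local to global mean square errors, see \cite{MT}.

\begin{lemma}\label{lem:gronwall}
Let $1/H$ be a positive integer and let $C_0,\eta\ge0$. Let $(e_j)$ be square integrable random vectors adapted to a filtration $(\Fc_j)$, with $e_0=0$. Assume that, for $j<1/H$,
\[
\|e_{j+1}\|_2\le\|e_j+u_j+m_j\|_2+H\eta,
\]
where $u_j$ is $\Fc_j$-measurable, $\EE[m_j\mid\Fc_j]=0$, and
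\[
\|u_j\|_2\le H(C_0\|e_j\|_2+\eta),\qquad\|m_j\|_2\le\sqrt H\,(C_0\|e_j\|_2+\eta).
\]
Then $\max_{j\le1/H}\|e_j\|_2\le C_1\eta$, where $C_1$ depends only on $C_0$.
\end{lemma}

\begin{proof}
By orthogonality, $\|e_j+u_j+m_j\|_2^2=\|e_j+u_j\|_2^2+\|m_j\|_2^2$. Using $(x+y)^2\le(1+H)x^2+(1+1/H)y^2$ twice, we find
\[
\|e_{j+1}\|_2^2\le(1+C_2H)\|e_j\|_2^2+C_2H\eta^2,
\]
where $C_2$ depends only on $C_0$. By induction, $\|e_j\|_2^2\le(\exp(C_2)-1)\,\eta^2$.
\end{proof}

\end{document}
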